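\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Lgen}{\Lambda_{\mathrm{gen}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restateglue}{Theorem \ref{thm glue}}
\newtheorem*{restateNL}{Theorem \ref{thm NL}}
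\newtheorem*{restatemain}{Theorem \ref{thm main}}

\title{$G_2$-instantons of every rank over twisted connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq2$, a twisted connected sum $G_2$-manifold with sufficiently long neck carries $G_2$-instantons with holonomy $SU(n)$, provided only that the $K3$ fibrations of its two building blocks are not isotrivial. No condition is placed on the matching, and the number of topological types of bundle obtained tends to infinity with the length of the neck.

The instantons are glued from Hermitian Yang-Mills connections which are flat at infinity. These come from modifications of the trivial bundle along Noether-Lefschetz fibres, and the gluing parameter is found by Lusternik-Schnirelmann theory.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

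This article proves a general existence theorem for irreducible instantons over compact manifolds with holonomy $G_2$.

Donaldson and Thomas \cite{DT} proposed to study such manifolds through their $G_2$-instantons, by analogy with gauge theory in dimensions three and four. The four-dimensional theory rests on Taubes' theorem \cite{Tau} that irreducible instantons of large charge exist over every compact oriented Riemannian $4$-manifold. There has been no comparable statement in dimension seven. Harmonic $2$-forms and the Levi-Civita connection always give solutions, but further instantons have only been built over special manifolds, such as orbifold resolutions admitting suitable gluing data \cite{Wal1,Pla}.

The largest known supply of compact $G_2$-manifolds is the twisted connected sum of Kovalev \cite{Kov}, extended in \cite{KL,CHNP1,CHNP2} to many millions of examples. One joins $W_+\times S^1$ to $W_-\times S^1$, where $W_\pm$ are asymptotically cylindrical Calabi-Yau $3$-folds whose $K3$ surfaces at infinity are matched by a hyper-K\"ahler rotation. S\'a Earp \cite{SaE} set out a programme for gauge theory over these spaces:
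\begin{description}
\item[(1)] solve the Hermitian Yang-Mills (HYM) equation over $W_\pm$;
\item[(2)] glue two solutions into an instanton over the compact manifold;
\item[(3)] describe the resulting moduli spaces.
\end{description}
He carried out step (1) for bundles which are stable over the $K3$ surface at infinity. Jacob and Walpuski \cite{JW} later completed the proof of exponential decay and allowed reflexive sheaves. For such bundles, step (2) is the gluing theorem of S\'a Earp and Walpuski \cite{SW}, which is the closest predecessor of the present work. That theorem is conditional. The two bundles, which are holomorphic for different complex structures, must induce the same anti-self-dual connection on the $K3$ surface, and their deformation spaces must meet transversely there. To my knowledge, the literature verifies these hypotheses for two particular pairs of Fano $3$-folds \cite{Wal2,MNS}. This leaves open whether a typical twisted connected sum has any irreducible $SU(n)$-instanton.

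\emph{Theorem \ref{thm main}} answers that question for every $n\geq2$. The idea is to give up stability at infinity and use bundles which are \emph{trivial} there, so that any two of the same rank match. The price is a degenerate gluing problem, with a free parameter in the group $PU(n)$. Because this group is compact and the instanton equation is variational, some values of the parameter must yield exact solutions.

Several ingredients are borrowed. The bundles are elementary transformations in the sense of Maruyama \cite{Mar}, of the kind used on surfaces by Lazarsfeld \cite{Laz}. Their HYM metrics come from Mochizuki's extension \cite{Moc} of Simpson's theorem \cite{Sim}; Zhang \cite{Zha} gives a related criterion for bundles which are polystable at infinity. The gluing parameter is familiar from connected sums of $4$-manifolds \cite[\S7.2]{DK}, and the reduction of a perturbed functional to a compact critical manifold is a classical device, see \cite{Wei}.

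\section*{Summary}
\addcontentsline{toc}{section}{Summary}

\emph{Section \ref{sec background}} recalls the twisted connected sum $(M_T,\varphi_T)$, with neck of length $2T$, of two $K3$-fibred building blocks.

\emph{Section \ref{sec HYM}} introduces \emph{vertical pairs of rank $n$}. Such a pair consists of a surface $S$ inside a fibre and a line bundle $Q\to S$, generated by $n$ sections, which is rigid as a sheaf on the block (\emph{Definition \ref{def pair}}). It determines an irreducible HYM connection which decays exponentially to the trivial one (\emph{Theorem \ref{thm HYM}}). \emph{Section \ref{sec glue}} shows that any two of these can be glued. In abridged form:

\begin{restateglue}
If both blocks contain a vertical pair of rank $n$ and $T$ is large, then a $PU(n)$-bundle over $(M_T,\varphi_T)$ carries at least $n+2$ gauge classes of irreducible $G_2$-instantons.
\end{restateglue}

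\emph{Section \ref{sec NL}} finds vertical pairs on the fibres where the Picard number jumps:

\begin{restateNL}
For each $n\geq2$, a non-isotrivial building block contains vertical pairs $(S,Q)$ of rank $n$ in which $S$ is a smooth fibre and $Q$ has arbitrarily large degree.
\end{restateNL}

These combine in \emph{Section \ref{sec conclusion}} to give the main result:

\begin{restatemain}
Let $(M_T,\varphi_T)$ be a twisted connected sum of two non-isotrivial building blocks, with any matching, and let $n\geq2$ and $N\geq1$. For all sufficiently large $T$ there are $N$ principal $SU(n)$-bundles over $M_T$, with distinct second Chern classes, each carrying at least $n+2$ gauge classes of $G_2$-instantons with holonomy $SU(n)$. The same holds for every coclosed $G_2$-structure sufficiently close to $\varphi_T$.
\end{restatemain}

A single node in a single fibre makes a block non-isotrivial. The blocks of Kovalev and Lee are isotrivial, but they too contain vertical pairs. Both points are treated in \emph{Subsection \ref{subsec examples}}. \emph{Appendix \ref{app facts}} states several quoted results.

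\section{$G_2$-instantons and twisted connected sums}
\label{sec background}

Throughout, $\Delta=d^*d$, and $C,c,\delta$ denote positive constants which may change from line to line.

\subsection{The instanton equation}

Let $\varphi$ be a $G_2$-structure and $\psi=*\varphi$. A connection $A$ on a principal bundle $P$ is a \emph{$G_2$-instanton} if $F_A\wedge\psi=0$. The linearised equation, with gauge fixing, is governed by the elliptic operator
\begin{equation}\label{eq L}
L_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big)
\quad\text{on}\quad(\Omega^0\oplus\Omega^1)(\ad P),
\end{equation}
which is formally self-adjoint when $d\psi=0$. If $\varphi$ is torsion-free, $L_A$ is the Dirac operator twisted by $\ad P$. If moreover $A$ is an instanton, the Lichnerowicz formula reads, in an orthonormal frame $(e_i)$,
\begin{equation}\label{eq Weitzenbock}
L_A^2(\xi,a)=\Big(\nabla_A^*\nabla_A\xi,\ \nabla_A^*\nabla_Aa+2\sum_i[F_A(e_i,\cdot),a(e_i)]\Big).
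\end{equation}

For a Calabi-Yau $3$-fold $(W,\omega,\Omega)$, the product $W\times S^1$ has the torsion-free structure
\[
\varphi=d\theta\wedge\omega+\mathrm{Re}\,\Omega,\qquad\psi=\tfrac12\omega^2-d\theta\wedge\mathrm{Im}\,\Omega.
\]
A real $2$-form on $W$ has zero wedge product with $\psi$ exactly when it is primitive of type $(1,1)$. So HYM connections on $PU(n)$-bundles over $W$ pull back to $G_2$-instantons. As in \cite{SaE}, $\hat F$ denotes the contraction of $F$ with $\omega$.

\subsection{Building blocks and their sum}

\begin{definition}
A \emph{building block} is a smooth projective $3$-fold $\bar W$ with a morphism $\tau:\bar W\to\pp^1$, such that $D=\tau^{-1}(\infty)$ is a smooth anticanonical $K3$ surface and $W=\bar W\setminus D$ is simply connected. Write $D_z=\tau^{-1}(z)$. The block is \emph{isotrivial} if the period map of its smooth fibres is locally constant.
\end{definition}

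This includes the building blocks of \cite{CHNP1,CHNP2}. By \cite[Theorem D]{HHN}, each K\"ahler class on $\bar W$ gives a Calabi-Yau structure $(\omega,\Omega)$ on $W$ with the following asymptotics. A smooth trivialisation of $\tau$ near $\infty$ identifies the end of $W$ with $\R_+\times S^1\times D$, in such a way that $\tau$ is a constant multiple of $e^{s+i\vartheta}$. There $(\omega,\Omega)$ converges to a product structure as $O(e^{-\delta s})$, with all derivatives.

A \emph{matching} of two blocks is a hyper-K\"ahler rotation $D_+\to D_-$. Let $M_\pm=W_\pm\times S^1$, with structures $\varphi_\pm$ and circle coordinates $\theta_\pm\in\R/2\pi\Z$. Using the matching and setting $\vartheta_\pm=\theta_\mp$, one identifies both cross-sections with
\[
X=S^1_{\theta_+}\times S^1_{\theta_-}\times D.
\]
Cutting $M_\pm$ at $s_\pm=T$ and joining the pieces gives a compact simply connected manifold $M_T$. It contains the \emph{neck} $[-T,T]\times X$, with coordinate $t=s_+-T=T-s_-$ and product structure $\varphi_\infty$. Interpolation gives a closed $G_2$-structure $\tilde\varphi_T$, equal to $\varphi_\pm$ outside $\{|t|\leq2\}$, such that
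\begin{equation}\label{eq neck}
|\nabla^k(\tilde\varphi_T-\varphi_\infty)|\leq C_ke^{-\delta(T-|t|)}\quad\text{on the neck.}
\end{equation}
All norms, adjoints and Hodge stars on $M_T$ will refer to the metric of $\tilde\varphi_T$, which has bounded geometry uniformly in $T$. Put $\tilde\psi_T=*\tilde\varphi_T$ and fix a H\"older exponent $\mu\in(0,1)$.

\begin{theorem}[{\cite[Theorem 5.34]{Kov}, see \cite[\S2.1]{SW}}]\label{thm Kovalev}
For large $T$ there is a torsion-free $G_2$-structure $\varphi_T$ on $M_T$, with holonomy $G_2$ and cohomologous to $\tilde\varphi_T$, such that $\|\varphi_T-\tilde\varphi_T\|_{C^{0,\mu}}\leq Ce^{-\delta T}$.
\end{theorem}

The manifolds $W$, $W\times S^1$ and $\R\times X$ have linear volume growth. Hence they admit exhausting cut-off functions $\chi_\ell$ with $\int|d\chi_\ell|^2\to0$, which gives a Liouville property.

\begin{lemma}\label{lem Liouville}
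On each of these manifolds, a bounded function with $\Delta f\leq0$ weakly is constant, and a bounded section with $\nabla^*\nabla v=0$ is parallel.
\end{lemma}
\begin{proof}
We may assume $f\geq0$. Testing against $\chi_\ell^2f$ gives $\int\chi_\ell^2|df|^2\leq4\int f^2|d\chi_\ell|^2\to0$. For the second statement use $\Delta|v|^2=-2|\nabla v|^2$.
\end{proof}

\section{Hermitian Yang-Mills problem for bundles trivial at infinity}
\label{sec HYM}

Fix a building block and a Calabi-Yau structure on $W$ as above.

\subsection{The concept of a vertical pair}

\begin{definition}\label{def pair}
A \emph{vertical pair of rank} $n\geq2$ consists of a smooth connected compact complex surface $S\subset W$, necessarily contained in a fibre of $\tau$, and a line bundle $Q\to S$ such that:
\begin{enumerate}
\item $Q$ is globally generated, $h^0(S,Q)=n$ and $H^1(S,Q)=H^2(S,Q)=0$;
\item regarded as a sheaf on $\bar W$, it satisfies $\Ext^1(Q,Q)=0$.
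\end{enumerate}
\end{definition}

Given such a pair, let $V=H^0(S,Q)$ and define $\cE$ by
\begin{equation}\label{eq E}
\boxed{\;0\longrightarrow\cE\longrightarrow V\otimes\cO_{\bar W}\longrightarrow Q\longrightarrow0.\;}
\end{equation}
Near a point of $S$, choose an equation $f$ for $S$, a basis $\sigma_0,\dots,\sigma_{n-1}$ of $V$ with $\sigma_0$ nonvanishing, and holomorphic extensions $q_i$ of the functions $\sigma_i/\sigma_0$. Then
\begin{equation}\label{eq frame}
f\sigma_0,\qquad\sigma_i-q_i\sigma_0\quad(1\leq i<n)
\end{equation}
is a local frame of $\cE$. So $\cE$ is a vector bundle of rank $n$, equal to $V\otimes\cO$ away from $S$. Write $\End_0\cE$ for its bundle of trace-free endomorphisms.

\begin{lemma}\label{lem rigid}
$H^0(\bar W,\End_0\cE)=H^1(\bar W,\End_0\cE)=0$.
\end{lemma}
\begin{proof}
Since $K_{\bar W}$ is trivial on $S$, Serre duality gives $\Ext^i(Q,\cO)=H^{3-i}(S,Q)^*=0$ for $i\leq2$. Also $H^1(\bar W,\cO)=0$. Applying $\Hom(\cdot,\cO)$ and $\Hom(\cdot,Q)$ to \eqref{eq E}, we find
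\[
\Hom(\cE,\cO)=V^*,\qquad\Ext^1(\cE,\cO)=0,\qquad\Hom(\cE,Q)=\End V/\C,
\]
where the last equality uses $\Ext^1(Q,Q)=0$. Applying $\Hom(\cE,\cdot)$ now gives the exact sequence
\[
0\to\Hom(\cE,\cE)\to\End V\to\End V/\C\to\Ext^1(\cE,\cE)\to0,
\]
whose middle arrow is the quotient map.
\end{proof}

\subsection{Analytic stability}

Fix a Hermitian product $K_0$ on $V$. A \emph{reference metric} is a Hermitian metric $H_0$ on $\cE$ which equals $K_0$ outside a compact subset of $W$. For a saturated coherent analytic subsheaf $\cF\subset\cE|_W$, set
\[
\deg\cF=\int_Wc_1(\cF,H_0)\wedge\omega^2\in[-\infty,\infty),
\]
where the Chern form is integrated over the locus on which $\cF$ is a subbundle.

\begin{proposition}\label{prop stable}
Let $d=\int_S\omega^2>0$. Then $\deg\cE=-d$, and $\deg\cF\leq-d$ for every nonzero saturated $\cF\subset\cE|_W$. In particular $\deg\cF/\rk\cF<\deg\cE/n$ whenever $0<\rk\cF<n$.
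\end{proposition}
\begin{proof}
Let $\cF'$ be the saturation of $\cF$ in $V\otimes\cO_W$. It defines a meromorphic map $\gamma$ from $W$ to a Grassmannian of subspaces of $V$, and $\Theta=-c_1(\cF',K_0)\geq0$ is the pull-back of the Fubini-Study form. We have $\det\cF=\det\cF'\otimes\cO(-\nu S)$, where $\nu=1$ if the map $\cF'\to Q$ is nonzero and $\nu=0$ otherwise. Both sheaves are subbundles outside codimension two, and the two metrics agree outside a compact set. So the Poincar\'e-Lelong formula gives
\[
\deg\cF=-\nu d-\int_W\Theta\wedge\omega^2.
\]
This proves $\deg\cE=-d$. It remains to show that $\nu=1$ whenever the integral is finite.

For all but countably many $z$, the fibre $D_z$ is smooth and meets the indeterminacy locus of $\gamma$ in a finite set. For these $z$,
\[
\int_{D_z}\Theta\wedge\omega=-\langle c_1(\det\cF')\cup[\omega],[D_z]\rangle
\]
is a nonnegative number independent of $z$. On the end we have $\Theta\wedge\omega^2\geq c\,\Theta\wedge\omega\wedge ds\wedge d\vartheta$, and the cylinder has infinite area. So if the integral is finite, that number is zero and $\gamma$ is constant on the general fibre.

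Since $\tau$ is proper with connected fibres, $\gamma$ is then the pull-back of a meromorphic, hence holomorphic, map on $\C$. Thus $\cF'|_S=V'\otimes\cO_S$ for a nonzero subspace $V'\subset V=H^0(S,Q)$, and this maps nontrivially to $Q$.
\end{proof}

\subsection{Existence and asymptotic behaviour of the solution}

\begin{theorem}\label{thm HYM}
The bundle $\cE|_W$ has a Hermitian metric $H$, uniformly equivalent to $H_0$, whose induced $PU(n)$-connection $A$ is HYM and irreducible. In a suitable trivialisation over the end, $A=d+O(e^{-\delta s})$ with all derivatives.
\end{theorem}
\begin{proof}
By \emph{Proposition \ref{prop stable}} and \emph{Lemma \ref{lem assumption}}, we may apply Mochizuki's \emph{Theorem \ref{thm Mochizuki}}. It gives a metric $H$, uniformly equivalent to $H_0$ and with the same determinant, such that the trace-free part of $\hat F_H$ vanishes.

Over the end, $H$ is a positive matrix function with constant determinant, $\hat F_H=0$ and $\nabla H\in L^2$. Since $H$ and $H^{-1}$ are bounded, so are all derivatives of $H$, by the interior estimates of \cite[Proposition 1]{BS} (proved in detail in \cite{JW}). In particular $\nabla H\to0$ uniformly as $s\to\infty$.

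For a constant metric $K$, Donaldson's function $\sigma=\tr(K^{-1}H)+\tr(H^{-1}K)-2n$ satisfies
\[
\Delta\sigma\leq-c|\nabla H|^2,\qquad|d\sigma|\leq C|H-K|\,|\nabla H|,
\]
uniformly for $K$ in a compact set. The first inequality follows from \cite[Lemma 3.1]{Sim}, and the second from $d\sigma=\tr\big((K^{-1}-H^{-1}KH^{-1})dH\big)$. Put $I(s_0)=\int_{s\geq s_0}|\nabla H|^2$ and let $K$ be the mean of $H$ over the slice $\{s=s_0\}$. Stokes' theorem and the Poincar\'e inequality on this connected slice give
\[
I(s_0)\leq C\int_{s=s_0}|d\sigma|\leq C\int_{s=s_0}|\nabla H|^2\leq-CI'(s_0).
\]
So $I$ decays exponentially. By interpolation, so do $\nabla H$ and all its derivatives. The unitary frame $H^{-1/2}$ is the required trivialisation.

Finally, a parallel section of $\End_0\cE|_W$ is holomorphic and bounded. It extends across $D$, so it vanishes by \emph{Lemma \ref{lem rigid}}.
\end{proof}

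Since $W$ is simply connected, the holonomy group of $A$ is connected. Its Lie algebra therefore acts irreducibly on $\C^n$, and so is semisimple. By Schur's lemma, the identity is the only gauge transformation preserving $A$.

\begin{proposition}\label{prop holonomy}
If $S$ is a smooth fibre of $\tau$, the holonomy group of $A$ is $PU(n)$.
\end{proposition}
\begin{proof}
This is clear for $n=2$, so let $n\geq3$, and say $S=D_0$. Let $\mathcal K\subset\End_0\cE$ be the bundle of complexified holonomy algebras. The orthogonal projection onto $\mathcal K$ is parallel, hence holomorphic. On a nearby fibre $D_z\neq S$ we have $\cE=V\otimes\cO$, so this projection is constant along $D_z$.

Let $Y$ be a local holomorphic vector field tangent to the fibres. Away from $S$, both the Chern connection $\nabla_Y$ and the trivial connection $d_Y$ preserve $\mathcal K$, so their difference normalises $\mathcal K$. As $\mathcal K$ is semisimple and irreducible, the trace-free part of $d_Y-\nabla_Y$ lies in $\mathcal K$.

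Now use the frame \eqref{eq frame} with $f=\tau$. The endomorphism $\tau(d_Y-\nabla_Y)$ extends continuously to $S$, where it is given by
\[
\tau\sigma_0\mapsto0,\qquad\sigma_i-q_i\sigma_0\mapsto-(Yq_i)\,\tau\sigma_0.
\]
By Riemann-Roch $Q^2=2n-4>0$, so $(q_i)$ is an immersion at a general point $x\in S$. Hence $\mathcal K_x$ contains two linearly independent nilpotent elements of rank one with the same image. By \emph{Theorem \ref{thm Katz}}, $\mathcal K_x$ is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$. In $\mathfrak{sp}_n$, an element of rank one is determined up to scale by its image, so $\mathcal K_x=\mathfrak{sl}_n$.
\end{proof}

\subsection{Bounded solutions of the linearised equation}

Denote also by $A$ the instanton obtained by pull-back to $W\times S^1$.

\begin{proposition}\label{prop kernel}
Let $u=(\xi,a)$ be a bounded solution of $L_Au=0$ on $W\times S^1$. Then $\xi=0$ and $a(\partial_\theta)=0$. If $u$ decays exponentially with all derivatives, then $u=0$.
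\end{proposition}
\begin{proof}
The field $\partial_\theta$ is parallel and $F_A(\cdot,\partial_\theta)=0$. By \eqref{eq Weitzenbock}, both $\xi$ and $a(\partial_\theta)$ are annihilated by $\nabla_A^*\nabla_A$. They are parallel by \emph{Lemma \ref{lem Liouville}}, hence zero.

Next, $L_A^2=-\partial_\theta^2+\mathcal D^2$, where $\mathcal D$ is a formally self-adjoint Dirac operator on $W$. The $k$-th Fourier coefficient of $u$ in $\theta$ is bounded and satisfies $\mathcal D^2u_k=-k^2u_k$. Pairing with $\chi_\ell^2u_k$ gives
\[
k^2\int\chi_\ell^2|u_k|^2\leq C\int|d\chi_\ell|^2|u_k|^2\longrightarrow0.
\]
So $a$ is pulled back from $W$. The equation says that $d_A^*a=0$ and that $d_Aa$ is primitive of type $(1,1)$. Equivalently, $\alpha=a^{0,1}\in\Omega^{0,1}(W,\End_0\cE)$ satisfies $\bar\partial\alpha=0$ and $\bar\partial^*\alpha=0$.

Suppose $\alpha$ decays exponentially. I first show that it has a bounded $\bar\partial$-primitive over the end, where $\End_0\cE$ is holomorphically trivial. The fibres near $D$ form a compact smooth family with $H^{0,1}(D_z)=0$. So the fibrewise Green operator gives a section $v_1$, decaying exponentially with all derivatives, such that $\alpha-\bar\partial v_1$ vanishes on each fibre. With $w=1/\tau$, this means
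\[
\alpha-\bar\partial v_1=\phi\,\frac{d\bar w}{\bar w},\qquad\phi=O(|w|^\delta).
\]
This form is $\bar\partial$-closed, so $\phi$ is holomorphic on the fibres and depends only on $w$. Since $\phi/\bar w\in L^p$ for some $p>2$, its Cauchy transform $v_2$ is bounded. Then $\alpha=\bar\partial(v_1+v_2)$ over the end.

Cut off $v_1+v_2$ and subtract its $\bar\partial$ from $\alpha$. What remains is a $\bar\partial$-closed form with compact support in $W$, which is $\bar\partial$-exact on $\bar W$ by \emph{Lemma \ref{lem rigid}}. Thus $\alpha=\bar\partial v$ on $W$ with $v$ bounded. As $A$ is HYM, $\nabla_A^*\nabla_Av=2\bar\partial^*\bar\partial v=0$. So $v$ is parallel and $\alpha=0$.
\end{proof}

\section{Gluing along a flat neck}
\label{sec glue}

Fix a matching pair of blocks and vertical pairs $(S_\pm,Q_\pm)$ of the same rank $n$. Let $A_\pm$ be the instantons over $M_\pm$ given by \emph{Theorem \ref{thm HYM}}. Write $G=PU(n)$ and $\fg$ for its Lie algebra. Let $\psi$ be any smooth $4$-form on $M_T$ such that
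\begin{equation}\label{eq psi}
d\psi=0,\qquad\|\psi-\tilde\psi_T\|_{C^{0,\mu}}\leq T^{-4}.
\end{equation}
By \emph{Theorem \ref{thm Kovalev}}, for large $T$ this includes the $4$-form of $\varphi_T$ and of every nearby coclosed $G_2$-structure. In this \emph{Section}, all estimates are uniform in $T$, in $\psi$ and in the gluing parameter, and $o(1)$ refers to $T\to\infty$.

\subsection{Approximate solutions and the gluing parameter}

Let $p_\pm$ be the frames over the ends provided by \emph{Theorem \ref{thm HYM}}. Cut off $A_\pm$ over $T-4\leq s_\pm\leq T-3$, so that it becomes the product connection beyond. For $g\in G$, the identification $p_-=p_+g$ defines a bundle $P_g\to M_T$ with a connection $A_g$. These bundles are all isomorphic, since $G$ is connected; let $P$ denote any one of them.

Over the whole neck we use the frame $p_+=p_-g^{-1}$. In it, $A_g=d+O(e^{-\delta(T-|t|)})$ with all derivatives, and $A_g=d$ for $|t|\leq3$. By \eqref{eq psi},
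\begin{equation}\label{eq error}
\|F_{A_g}\wedge\psi\|_{C^{0,\mu}}\leq CT^{-4}.
\end{equation}

Fix a smooth function $\beta(t)\geq0$ with support in $(-1,1)$ and integral $1$, and define
\[
j:\fg\to\Omega^1(\ad P_g),\qquad j\zeta=\zeta\,\beta(t)\,dt.
\]
These forms move the gluing parameter. Indeed, on $\{|t|\leq3\}$ the connection $A_g+j\zeta$ is flat, with parallel frame $p_+\exp(-\zeta\int_{-1}^t\beta)$. This gives an isomorphism
\begin{equation}\label{eq chart}
(P_{e^\zeta g},A_{e^\zeta g})\cong(P_g,A_g+j\zeta),
\end{equation}
which is the identity on each of the two pieces outside $\{|t|<1\}$.

\subsection{The linear estimate}

To account for the gluing parameter, enlarge the operator \eqref{eq L} to
\[
\cL_g(\xi,a,\eta)=\big(d_{A_g}^*a,\ d_{A_g}\xi+*(\psi\wedge d_{A_g}a)+j\eta,\ j^*a\big),
\]
acting on $(\Omega^0\oplus\Omega^1)(\ad P_g)\oplus\fg$. Here $j^*$ is the $L^2$-adjoint of $j$, so $\cL_g$ is self-adjoint. Norms of triples include the norm of the component in $\fg$.

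\begin{proposition}\label{prop linear}
For large $T$ the operator $\cL_g$ is invertible, and
\[
\|\mathbf u\|_{C^{1,\mu}}\leq CT\|\cL_g\mathbf u\|_{C^{0,\mu}},\qquad
\|\mathbf u\|_{L^2}\leq CT\|\cL_g\mathbf u\|_{L^2}.
\]
\end{proposition}

The proof is by contradiction, as in \cite{SW}; see \cite{Lan} for polynomial bounds in neck-stretching problems in general. What is specific here is that \emph{Proposition \ref{prop kernel}} excludes $d\theta_+$ on one side and $d\theta_-$ on the other. The interchange of the circles thus supplies the transversality.

\begin{proof}
The first estimate, applied to eigenvectors, shows that every eigenvalue of $\cL_g$ has modulus at least $c/T$. This implies the other assertions.

Suppose the first estimate fails. By the uniform Schauder estimates there are $T_i\to\infty$, forms $\psi_i$, parameters $g_i$ and triples $\mathbf u_i=(u_i,\eta_i)$, with $u_i=(\xi_i,a_i)$, such that
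\[
\|u_i\|_{C^0}+|\eta_i|=1,\qquad\|u_i\|_{C^{1,\mu}}\leq C,\qquad T_i\|\cL_{g_i}\mathbf u_i\|_{C^{0,\mu}}\to0.
\]
Pass to a subsequence so that $g_i$ converges, $\eta_i\to\eta$, and $u_i$ converges in $C^1_{\mathrm{loc}}(M_\pm)$ to bounded solutions of $L_{A_\pm}u_\pm=0$.

\emph{The zero modes.} The operator \eqref{eq L} of the product connection over $\R\times X$ has the form $L_\infty=J\partial_t+\mathcal D_X$. Here $\mathcal D_X$ is self-adjoint on $X$, and $J$ is a parallel isometry with $J(\eta,0)=(0,\eta\,dt)$. Since $L_\infty^2=\nabla^*\nabla$ and a $K3$ surface has no parallel $1$-forms,
\[
\ker\mathcal D_X=\fg\otimes\langle1,\ dt,\ d\theta_+,\ d\theta_-\rangle.
\]
Let $h_i(t)$ be the $L^2(X)$-projection of $u_i(t,\cdot)$ to this kernel. By \eqref{eq neck}, \eqref{eq psi} and the decay of $A_\pm$, projecting the equation gives
\begin{equation}\label{eq ODE}
h_i'(t)=-\beta(t)(\eta_i,0)+O(e^{-\delta(T_i-|t|)})+o(T_i^{-1}).
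\end{equation}
We may assume $h_i(-1)\to h_+$ and $h_i(1)\to h_-$. Integrating \eqref{eq ODE},
\begin{equation}\label{eq modes}
h_-=h_+-(\eta,0),\qquad|h_i(t)-h_\pm|\leq Ce^{-\delta(T_i-|t|)}+o(1)\quad\text{for }\mp t\geq1.
\end{equation}

\emph{The two ends.} A bounded solution of $L_{A_\pm}u_\pm=0$ converges exponentially, with all derivatives, to an element of $\ker\mathcal D_X$ \cite[Proposition 3.5]{SW}. By \eqref{eq modes} this element is $h_\pm$, up to a constant change of frame. \emph{Proposition \ref{prop kernel}} then gives
\[
h_+\in\fg\otimes\langle dt,d\theta_-\rangle,\qquad h_-\in\fg\otimes\langle dt,d\theta_+\rangle.
\]
Comparing with \eqref{eq modes}, we get $\eta=0$ and $h_+=h_-=\zeta\,dt$ for some $\zeta\in\fg$. By \eqref{eq ODE}, $h_i\to\zeta\,dt$ uniformly on $[-1,1]$, so $j^*a_i\to\mathrm{Vol}(X)\,\zeta$. But $j^*a_i\to0$, hence $\zeta=0$. So $u_\pm$ decay exponentially, and they vanish by \emph{Proposition \ref{prop kernel}}.

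\emph{The neck.} We now have $\|u_i\|_{C^0}\to1$, and the maximum is attained at points of the neck with $T_i-|t_i|\to\infty$. Translating by $t_i$, we obtain in the limit a nonzero bounded solution of $L_\infty u=0$ on $\R\times X$. It is parallel by \emph{Lemma \ref{lem Liouville}}, so it lies in $\ker\mathcal D_X$. Its projection to that kernel vanishes by \eqref{eq modes}, a contradiction.
\end{proof}

\subsection{Reduction to a function on the group}

We first solve the instanton equation up to two Lagrange multipliers $\xi$ and $\eta$:
\begin{equation}\label{eq nonlinear}
\cL_g(\xi,a,\eta)+\Big(0,\ *\big(\psi\wedge(F_{A_g}+\tfrac12[a\wedge a])\big),\ 0\Big)=0.
\end{equation}

\begin{lemma}\label{lem IFT}
For large $T$, equation \eqref{eq nonlinear} has a unique solution $\mathbf u_g=(\xi_g,a_g,\eta_g)$ of $C^{1,\mu}$-norm at most $T^{-2}$. It is smooth and depends smoothly on $g$. Under the identification \eqref{eq chart}, for $|\zeta|\leq1$,
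\begin{equation}\label{eq bounds}
\|\mathbf u_g\|_{C^{1,\mu}}\leq CT^{-3},\qquad\|\partial_\zeta\mathbf u_{e^\zeta g}\|_{C^{1,\mu}}\leq CT^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Apply $\cL_g^{-1}$ to write \eqref{eq nonlinear} as a fixed point problem. On the ball of radius $T^{-2}$, the resulting map has Lipschitz constant at most $CT^{-1}$. By \eqref{eq error} it moves the origin by at most $CT^{-3}$. This gives existence, uniqueness and the first bound. Smoothness follows from elliptic regularity.

Under \eqref{eq chart} the curvature term does not depend on $\zeta$. The operator $\cL_{e^\zeta g}$ depends smoothly on $\zeta$, only through terms of order zero supported in $\{|t|\leq1\}$, and its $\zeta$-derivative is bounded independently of $T$. The linearisation of \eqref{eq nonlinear} at the solution differs from $\cL_{e^\zeta g}$ by $O(T^{-3})$, so its inverse has norm at most $CT$. The implicit function theorem gives smooth dependence, with derivative bounded by $CT\cdot T^{-3}$.
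\end{proof}

Put $B_g=A_g+a_g$ and $R_g=*(\psi\wedge F_{B_g})$. Equation \eqref{eq nonlinear}, the Bianchi identity and $d\psi=0$ give
\begin{equation}\label{eq R}
R_g=-d_{A_g}\xi_g-j\eta_g,\qquad d_{B_g}^*R_g=0.
\end{equation}
Define a $1$-form on $G$ by $\dot g\mapsto\langle R_g,\dot B_g\rangle_{L^2}$, using any local identification of the bundles $P_g$. Changing the identification adds a $d_{B_g}$-exact term to $\dot B_g$, so the form is well defined by \eqref{eq R}. In the chart \eqref{eq chart} it is the differential, along our family, of the Chern-Simons functional
\[
A_g+b\longmapsto\int_{M_T}\big\langle b\wedge(F_{A_g}+\tfrac12d_{A_g}b+\tfrac16[b\wedge b])\big\rangle\wedge\psi.
\]
So it is closed. Since $H^1(G,\R)=0$, it equals $d\Phi$ for a smooth function $\Phi:G\to\R$.

\begin{proposition}\label{prop critical}
For large $T$, every critical point $g$ of $\Phi$ satisfies $F_{B_g}\wedge\psi=0$.
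\end{proposition}
\begin{proof}
Drop the subscript $g$ from $R,\xi,a,\eta$, and use $L^2$-norms. By \eqref{eq R} we have $\cL_g(\xi,0,\eta)=(0,-R,0)$, so
\[
\|\xi\|+|\eta|\leq CT\|R\|.
\]
Evaluate $d\Phi$ in the direction $\zeta=\eta$ of the chart \eqref{eq chart}. Then $\dot B=j\eta+\dot a$, and $\|\dot a\|\leq CT^{-3/2}|\eta|$ by \eqref{eq bounds}, because $M_T$ has volume $O(T)$. Using \eqref{eq R},
\[
0=\langle R,j\eta+\dot a\rangle=-\|R\|^2-\langle R,d_{A_g}\xi\rangle+\langle R,\dot a\rangle=-\|R\|^2+\langle R,[a,\xi]+\dot a\rangle.
\]
Therefore $\|R\|\leq CT^{-3}\|\xi\|+CT^{-3/2}|\eta|\leq CT^{-1/2}\|R\|$, and $R=0$.
\end{proof}

\begin{lemma}\label{lem distinct}
For large $T$, the connections $B_g$ and $B_{g'}$ are gauge equivalent only if $g=g'$.
\end{lemma}
\begin{proof}
Let $\kappa$ be an isomorphism with $\kappa^*B_g=B_{g'}$. On each half of $M_T$ we have $A_g=A_{g'}$, so there $\kappa$ is a gauge transformation with $|\nabla_{A_g}\kappa|\leq CT^{-3}$. The connections $A_\pm$ have trivial stabiliser, so by Arzel\`a-Ascoli $\kappa=1+o(1)$ on compact subsets of $M_\pm$. Integrating along the neck, the same holds over each half. Comparing at $t=0$ gives $g'=e^\zeta g$ with $\zeta=o(1)$.

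Under \eqref{eq chart} we can then write $\kappa=e^\chi$ on $M_T$, with $\|\chi\|_{C^0}=o(1)$. The relation $\kappa^*B_g=B_{g'}$ becomes
\[
d_{B_g}\chi=(1+o(1))(j\zeta+a_{g'}-a_g),\qquad\text{where }|a_{g'}-a_g|\leq CT^{-2}|\zeta|.
\]
Fix compact domains in $M_\pm$ over which $A_\pm$ are irreducible. On these, $\sup|\chi|\leq C\sup|d_{B_g}\chi|\leq CT^{-2}|\zeta|$. Integrating along the neck from both sides gives $|\chi|\leq CT^{-1}|\zeta|$ at $t=\pm1$. Integrating from $t=-1$ to $t=1$, where $B_g=d+O(T^{-3})$, now gives $|\zeta|\leq o(1)|\zeta|$. So $\zeta=0$.
\end{proof}

\begin{theorem}\label{thm glue}
Let $(S_\pm,Q_\pm)$ be vertical pairs of rank $n$ in a matching pair of building blocks. For all large $T$ and all $\psi$ satisfying \eqref{eq psi}, the $PU(n)$-bundle $P\to M_T$ carries at least $n+2$ gauge classes of irreducible connections $B$ with $F_B\wedge\psi=0$. As $T\to\infty$, they converge to $A_\pm$ in $C^1_{\mathrm{loc}}(M_\pm)$. If $S_+$ or $S_-$ is a smooth fibre, their holonomy group is $PU(n)$.
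\end{theorem}
\begin{proof}
The function $\Phi$ has at least $n+2$ critical points [\emph{Lemma \ref{lem LS}}]. By \emph{Proposition \ref{prop critical}} and \emph{Lemma \ref{lem distinct}}, these give inequivalent solutions. Convergence follows from \eqref{eq bounds}.

By the Ambrose-Singer theorem, the holonomy algebra of $A_\pm$ is spanned by finitely many values of the curvature, transported to a base point along fixed paths. The corresponding elements for $B$ converge to these. For a finite subset of $\fg$, having zero centraliser and spanning $\fg$ are both open conditions. The remaining assertions therefore follow from \emph{Theorem \ref{thm HYM}} and \emph{Proposition \ref{prop holonomy}}.
\end{proof}

\section{Vertical pairs on Noether-Lefschetz fibres}
\label{sec NL}

In a non-isotrivial family of $K3$ surfaces the Picard number jumps on a dense set \cite{Ogu}, and such loci equidistribute \cite{Tay}. We need more: a new class of prescribed square, which is obstructed at first order and has no base points. The difficulty is that the family is fixed, so other classes may appear on the same fibre and create base curves. I rule this out by an explicit choice of classes.

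\subsection{A sequence of special fibres}

Over a small disc of regular values of $\tau$ in $\C$, identify $H^2(D_z,\Z)$ with the $K3$ lattice $\Lambda$. Write the intersection form as a product, and fix a Euclidean norm $|\cdot|$ on $\Lambda_\R$. Let $\varpi(z)\in\Lambda_\C$ be the class of a nonzero holomorphic $2$-form on $D_z$, depending holomorphically on $z$. Thus $\mathrm{Pic}(D_z)=\{x\in\Lambda:\varpi(z)x=0\}$. Let $h\in\Lambda$ be the restriction of an ample class on $\bar W$, and set
\[
\Lgen=\{x\in\Lambda:\varpi(z)x=0\text{ for all }z\}.
\]

\begin{lemma}\label{lem Ext}
If $Q$ is a line bundle on $S=D_z$ with $\varpi'(z)\,c_1(Q)\neq0$, then $\Ext^1_{\bar W}(Q,Q)=0$.
\end{lemma}
\begin{proof}
This group classifies first-order deformations of the sheaf $Q$. The local-to-global spectral sequence gives an exact sequence
\begin{equation}\label{eq Ext}
0\to H^1(S,\cO)\to\Ext^1(Q,Q)\to H^0(S,\mathcal N_{S/\bar W}),
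\end{equation}
in which the last arrow records the motion of the support. Here $H^1(S,\cO)=0$ and the normal bundle is trivial. A nonzero element would thus extend $Q$ to the first-order deformation of $S$ given by $\tau$. Then $c_1(Q)$ would remain of type $(1,1)$ to first order, contrary to the hypothesis.
\end{proof}

Assume from now on that the block is not isotrivial. Fix $n\geq2$ and put $m=2n-4$.

\emph{An isotropic class.} Choose a point at which $\varpi'\notin\C\varpi$. There $\varpi'$ has a nonzero $(1,1)$-component. The space $H^{1,1}_\R$ has signature $(1,19)$, so it is spanned by null vectors. Hence there is a real null vector $e$ for which $\varpi(z)e$ has a simple zero. Such a zero persists under perturbation of $e$, and rational vectors are dense in the null cone of $\Lambda_\R$. After rescaling $e$ and recentring the disc, we obtain a primitive $e\in\Lambda$ with
\[
e^2=0,\qquad eh>0,\qquad\varpi_0e=0,\qquad\varpi'(0)e\neq0,
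\]
where $\varpi_0=\varpi(0)$. We do not assume that $e$ is nef.

Choose $e^*\in\Lambda$ with $(e^*)^2=0$ and $ee^*=1$. The orthogonal complement $\Lambda'$ of $e$ and $e^*$ is even and unimodular, of signature $(2,18)$. Since $\varpi_0e=0$, the real and imaginary parts of $\varpi_0$ project to a positive plane in $\Lambda'_\R$. So the kernel $\Pi$ of $\varpi_0:\Lambda'_\R\to\C$ is negative definite of dimension $18$, and
\begin{equation}\label{eq negative}
w^2\leq-c|w|^2+C|\varpi_0w|^2\qquad\text{for all }w\in\Lambda'_\R.
\end{equation}
Put $\Lambda_0=\Lambda'\cap\Pi$.

\emph{A congruence condition.} There is $y_0\in\Lambda'$ such that
\begin{equation}\label{eq y0}
y_0^2=m,\qquad y_0\notin\Lambda_0+3\Lambda'.
\end{equation}
To see this, split off a hyperbolic plane, $\Lambda'=\langle e_1,e_1^*\rangle\oplus\Lambda''$. For $u\in\Lambda''$, the vector $e_1+\frac12(m-u^2)e_1^*+u$ has square $m$. Comparing $u$ with $-u$, we see that the span of these vectors modulo $3$ contains $\Lambda''$. Taking $u^2=0$ and $u^2=-2$, it also contains $e_1^*$ and $e_1$. So they span $\Lambda'/3\Lambda'$, whereas $\Lambda_0$ has rank at most $18$.

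\emph{The classes.} Choose $y_j\in y_0+3\Lambda'$ at bounded distance from $\Pi$, with $|y_j|\to\infty$. Adding a fixed vector of $3\Lambda'$ where necessary, we arrange that $\varpi_0(y_j+3e^*)\neq0$. Since $y_j^2\equiv m\pmod6$, we may define
\begin{equation}\label{eq v}
\boxed{\;v_j=r_je+y_j+3e^*\in\Lambda,\qquad r_j=\tfrac16(m-y_j^2).\;}
\end{equation}
Then $v_j^2=m$, and $v_j$ is primitive because $y_j\notin3\Lambda'$. By \eqref{eq negative}, $r_j\to\infty$ and $|y_j|\leq Cr_j^{1/2}$, so $v_j/r_j\to e$. Moreover $\varpi_0v_j$ is bounded and nonzero. For large $j$, therefore, $0<v_jh\leq Cr_j$, and $\varpi(z)v_j$ has a simple zero $z_j$ with
\begin{equation}\label{eq zj}
0<|z_j|\leq C/r_j.
\end{equation}
In particular $v_j\in\mathrm{Pic}(D_{z_j})$ lies in the closure of the positive cone.

\begin{claim}\label{claim}
Let $j$ be large and let $x\in\mathrm{Pic}(D_{z_j})$ satisfy $xh>0$.
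\begin{enumerate}
\item[(a)] If $x^2=-2$ and $xv_j<0$, then $x\in\Lgen$.
\item[(b)] If $m>0$, it is impossible that $x^2=0$ and $xv_j=1$.
\end{enumerate}
\end{claim}

\subsection{Proof of \emph{Claim \ref{claim}}}

Suppress the index $j$; all constants will be independent of it. Suppose $x$ satisfies the numerical conditions in (a) or in (b). Put $k=-xv$ and $b=xe$, so that $k\geq1$ in case (a) and $k=-1$ in case (b).

\emph{A first bound.} In case (a), the reflection $v-kx$ lies in the closed positive cone. In case (b) so does $v-\frac m2x$, since it has square zero and pairs positively with $v$. In both cases $|k|\,xh\leq vh$. The Hodge index theorem on $D_z$ gives $|x|\leq C\,xh$, uniformly for small $z$. Hence
\begin{equation}\label{eq first}
|k|\,|x|\leq Cr.
\end{equation}
Also, by \eqref{eq zj},
\begin{equation}\label{eq almost}
|\varpi_0x'|\leq C|x'|/r\qquad\text{for every }x'\in\mathrm{Pic}(D_z).
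\end{equation}

\emph{The case $b\geq1$.} The class $x'=3x-bv\in\mathrm{Pic}(D_z)$ is orthogonal to $e$. So $x'=pe+w$ with $p\in\Z$ and $w\in\Lambda'$, where $w\equiv-by\pmod{3\Lambda'}$. Computing $(x')^2$ and $x'v$ gives
\begin{equation}\label{eq w}
w^2=9x^2+6bk+b^2m,\qquad3p+wy=-3k-bm.
\end{equation}
The second identity and \eqref{eq almost} yield
\begin{equation}\label{eq w2}
|\varpi_0w|=|\varpi_0x'|\leq C\Big(\frac{|w|}{r^{1/2}}+\frac{|k|+b}{r}\Big).
\end{equation}
The last term is bounded, by \eqref{eq first}. Substituting in \eqref{eq negative}, we get for large $j$
\[
9x^2+6bk+b^2m+\tfrac c2|w|^2\leq C.
\]
In both cases this bounds $b$, $k$ and $w$. So $w$ ranges over a finite set, and \eqref{eq w2} forces $\varpi_0w=0$ for large $j$. That is, $w\in\Lambda_0$.

By \eqref{eq y0} and the congruence for $w$, the integer $b$ is divisible by $3$, so $b\geq3$. The first identity in \eqref{eq w} now gives $w^2\geq0$: it reads $w^2=-18+6bk+b^2m$ in case (a), and $w^2=b(bm-6)$ with $m\geq2$ in case (b). As $\Lambda_0$ is negative definite, $w=0$. Since $z\neq0$ is small, $\varpi(z)e\neq0$, so $p=0$ too. Thus $3x=bv$ and $9x^2=b^2m$, which is false in both cases.

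\emph{The case $b\leq0$.} I first show that $x$ is bounded. By \eqref{eq first} and \eqref{eq almost}, $\varpi_0x$ is bounded. So $x$ lies at bounded distance from its projection $\bar x$ to $H^{1,1}_\R(D_0)$, and $\bar x^2\geq-C$. Let $\lambda=h^2/(2eh)>0$, so that $e'=h-\lambda e$ is null, and write
\[
\bar x=a_1e+a_2e'+u,\qquad ue=ue'=0.
\]
Here $u$ lies in a negative definite space. We have $a_2=b/(eh)\leq0$, and $xh>0$ gives $a_1>\lambda|a_2|$. Both terms of $\bar x^2=2a_1b+u^2$ are nonpositive, so both are bounded. If $b\leq-1$, it follows that $x$ is bounded.

If $b=0$, it follows that $x=pe+w$ with $w\in\Lambda'$ bounded and $p\geq-C$. From $3p+wy=xv\leq1$ we get $p\leq Cr^{1/2}$. Then \eqref{eq almost} shows that $\varpi_0x=\varpi_0w$ tends to zero, so it vanishes for large $j$. Consequently
\[
0=\frac{\varpi(z)-\varpi_0}{z}\,x=p\,\big(\varpi'(0)e+o(1)\big)+O(1).
\]
Hence $p$ is bounded, and so is $x$.

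Thus $x$ lies in a fixed finite subset of $\Lambda$. For each element of that set, the holomorphic function $\varpi(\cdot)x$ either vanishes identically or has no zero in a small punctured disc. By \eqref{eq zj}, we conclude that $x\in\Lgen$ for large $j$. This proves (a).

In case (b), $x$ and $e$ are then null classes in the closed positive cone of $D_0$ with $xe\leq0$. So they are proportional, which contradicts $e\notin\Lgen$.\qed

\subsection{Existence of vertical pairs}

\begin{theorem}\label{thm NL}
For each $n\geq2$, a non-isotrivial building block contains vertical pairs $(S,Q)$ of rank $n$ in which $S$ is a smooth fibre and $Q$ has arbitrarily large degree.
\end{theorem}
\begin{proof}
Let $j$ be large and $S=D_{z_j}$. For a class $v\in\mathrm{Pic}(S)$ in the closed positive cone, let $\mathcal R(v)$ be the set of effective classes $x$ with $x^2=-2$ and $xv<0$. By \emph{Claim \ref{claim}}(a), $\mathcal R(v_j)\subset\Lgen$.

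Suppose $\mathcal R(v)\subset\Lgen$ and $v$ is not nef. Then $\mathcal R(v)$ contains a smooth rational curve $\Gamma$. The reflection $s_\Gamma$ permutes the other effective classes of square $-2$, so
\[
\mathcal R(s_\Gamma v)=s_\Gamma\big(\mathcal R(v)\setminus\{\Gamma\}\big)\subset\Lgen.
\]
It also lowers the positive integer $vh$. So finitely many reflections in classes of $\Lgen$ take $v_j$ to the class of a primitive nef line bundle $Q_j$, of square $m$.

Since $c_1(Q_j)-v_j\in\Lgen$, the function $\varpi(z)c_1(Q_j)=\varpi(z)v_j$ has a simple zero at $z_j$. By \emph{Lemma \ref{lem Ext}}, $\Ext^1(Q_j,Q_j)=0$. The reflections preserve $\mathrm{Pic}(S)$ and its positive cone, so for $m>0$ \emph{Claim \ref{claim}}(b) shows that no elliptic curve has degree one with respect to $Q_j$. By \emph{Theorem \ref{thm SD}}, $(S,Q_j)$ is a vertical pair of rank $m/2+2=n$.

If the degrees $Q_jh$ were bounded, only finitely many classes $c_1(Q_j)$ would occur. None lies in $\Lgen$, so the points $z_j\neq0$ could not converge to $0$.
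\end{proof}

\section{Conclusion}
\label{sec conclusion}

\subsection{Solution of the existence problem}

It remains to identify the bundle of \emph{Theorem \ref{thm glue}}.

\begin{lemma}\label{lem topology}
If $S_+$ and $S_-$ are smooth fibres, then $P$ lifts to an $SU(n)$-bundle $E$. In real cohomology, $c_2(E)$ is Poincar\'e dual to $[C_+\times S^1_{\theta_+}]+[C_-\times S^1_{\theta_-}]$, where $C_\pm\in|Q_\pm|$. In particular,
\begin{equation}\label{eq charge}
\langle c_2(E)\cup[\varphi_T],[M_T]\rangle=2\pi\Big(\int_{C_+}\omega_++\int_{C_-}\omega_-\Big).
\end{equation}
\end{lemma}
\begin{proof}
The bundle $P$ is associated to the vector bundle $E$ obtained by joining the pull-backs of $\cE_\pm$ along their trivialisations at infinity. By \eqref{eq E}, $-c_1(E)$ is dual to $[S_+\times S^1_{\theta_+}]+[S_-\times S^1_{\theta_-}]$. The first cycle is homologous to a copy of $D\times S^1_{\theta_+}$ in the neck. Because the circles are interchanged, this copy bounds the truncation of $W_-\times\{\mathrm{pt}\}$. The second cycle is null-homologous for the same reason. So $c_1(E)=0$ integrally.

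The normal bundle of $\iota:S_\pm\to W_\pm$ is trivial. Riemann-Roch for this embedding gives $\mathrm{ch}(\cE_\pm)-n=-\iota_*e^{c_1(Q_\pm)}$ in compactly supported cohomology, which determines $c_2(E)$. Finally, $[\varphi_T]=[\tilde\varphi_T]$, and $\tilde\varphi_T$ restricts to $d\theta_\pm\wedge\omega_\pm$ on $C_\pm\times S^1$.
\end{proof}

\begin{theorem}\label{thm main}
Let $(M_T,\varphi_T)$ be a twisted connected sum of two non-isotrivial building blocks, with any matching, and let $n\geq2$ and $N\geq1$. For all sufficiently large $T$ there are $N$ principal $SU(n)$-bundles over $M_T$, with distinct second Chern classes, each carrying at least $n+2$ gauge classes of connections $B$ such that
\[
\boxed{\;F_B\wedge*_{\varphi_T}\varphi_T=0,\qquad\mathrm{Hol}(B)=SU(n).\;}
\]
The same holds for every coclosed $G_2$-structure sufficiently close to $\varphi_T$ in $C^{0,\mu}$.
\end{theorem}
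\begin{proof}
By \emph{Theorem \ref{thm NL}}, we can make $N$ choices of vertical pairs $(S_\pm,Q_\pm)$ of rank $n$, on smooth fibres, for which the numbers \eqref{eq charge} are distinct. Apply \emph{Theorem \ref{thm glue}} to each choice, and lift the resulting connections by \emph{Lemma \ref{lem topology}}.
\end{proof}

\subsection{Examples}
\label{subsec examples}

The hypothesis of \emph{Theorem \ref{thm main}} is easy to check.

\begin{lemma}\label{lem node}
If $\tau$ has a nondegenerate critical point, the block is not isotrivial.
\end{lemma}
\begin{proof}
Say $\tau=x_1^2+x_2^2+x_3^2$ in local coordinates, and consider the $2$-form $\varpi(z)=\Omega/d\tau$ on $D_z$. Its period over the vanishing sphere is asymptotic to a nonzero multiple of $\sqrt z$. If the block were isotrivial, then over a sector the class of $\varpi(z)$ would be a multiple of a fixed class, and that multiple would tend to $0$ with $z$. But $\int_{D_z}\varpi\wedge\bar\varpi$ is bounded away from zero, by the contribution near any regular point of $\tau$ on $D_0$.
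\end{proof}

\emph{Fano and semi-Fano blocks.} The blocks of \cite{Kov,CHNP1} are obtained by blowing up the base curve of a general anticanonical pencil on a Fano or weak Fano $3$-fold $Y$. \emph{Lemma \ref{lem node}} applies whenever some member of the pencil has a node.

This always happens if $|-K_Y|$ defines a morphism birational onto its image, for instance if $-K_Y$ is very ample. Indeed, a covering family of rational curves on $Y$ has anticanonical degree at least two, so the image is not covered by lines. Its dual variety is therefore a hypersurface, and a general tangent hyperplane cuts out a node. It follows that the period map on $|-K_Y|$ is nonconstant. So a general pencil through \emph{any} given smooth member $D$ is non-isotrivial, and the choice of that pencil does not affect the matching.

\emph{Quartic surfaces.} Take $Y_\pm=\pp^3$, and suppose that neither $D_+$ nor $D_-$ contains a line. The quartics containing a line form a hypersurface of degree $320$, whose general member is smooth \cite{EH}. A general pencil through $D_\pm$ meets it transversely at $320$ smooth quartics $S$. On each, the plane cubics residual to a line $\ell\subset S$ form an elliptic pencil $|Q|$.

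If $Q$ extended to first order along the pencil of quartics, so would $\ell$, because $H^1(S,\cO(\ell))=0$. This would contradict transversality. So each block contains $320$ vertical pairs of rank $2$ and degree $3$. The corresponding HYM connections are inequivalent, since $\cE$ is unstable on $S$ and trivial on every other fibre. By \emph{Theorem \ref{thm glue}}, for large $T$ the sum carries at least
\[
4\cdot320^2=409\,600
\]
inequivalent irreducible $SU(2)$-instantons, all with the same class $c_2\in H^4(M_T,\R)$.

\emph{Kovalev-Lee blocks.} The blocks of \cite{KL} are resolutions of $(D\times\pp^1)/\Z_2$, where $\Z_2$ acts on $D$ by a non-symplectic involution with fixed points. They are isotrivial, but each singular fibre contains a copy of the smooth rational surface $D/\Z_2$.

\begin{corollary}\label{cor KL}
Suppose that each of the two blocks is non-isotrivial or of Kovalev-Lee type. Then $(M_T,\varphi_T)$ carries irreducible $PU(3)$-instantons for all large $T$. The same holds for $PU(n)$, for any given $n\geq2$, provided neither block is of Kovalev-Lee type with $D/\Z_2=\pp^2$.
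\end{corollary}
\begin{proof}
A smooth rational surface $S\subset W$ has normal bundle $K_S$. By \eqref{eq Ext}, every line bundle on $S$ satisfies $\Ext^1(Q,Q)=0$. If $S\neq\pp^2$, it admits a morphism to $\pp^1$ with general fibre $\pp^1$, and the pull-back of $\cO(n-1)$ gives a vertical pair of rank $n$. If $S=\pp^2$, then $\cO(1)$ gives one of rank $3$. Now apply \emph{Theorems \ref{thm NL}} and \emph{\ref{thm glue}}.
\end{proof}

\subsection{Future developments}

Three limitations should be noted. The required neck length depends on $n$ and $N$, so \emph{Theorem \ref{thm main}} does not produce infinitely many bundles for one fixed metric. The instantons are not shown to be unobstructed. And I have no construction of vertical pairs in an isotrivial block whose fibres contain no smooth rational surface.

The second point bears on step (3) of the programme. Since $PU(n)$ has Euler characteristic zero, one expects the solutions coming from a given choice of vertical pairs to cancel in a signed count, and to contribute the homology of $PU(n)$ to a Floer-type refinement. Computing the leading term of $\Phi$ as $T\to\infty$ would be a first test of this expectation.

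\appendix
\section{Facts from analysis, geometry and topology}
\label{app facts}

\subsection{Hermitian Yang-Mills metrics in infinite volume}

\begin{theorem}[{\cite[Assumption 2.1, Theorem 2.5]{Moc}}]\label{thm Mochizuki}
Let $W$ be a connected K\"ahler manifold on which bounded subharmonic functions are harmonic. Suppose there is an integrable function $\rho>0$ such that every bounded $f\geq0$ with $\Delta f\leq B\rho$ weakly satisfies
\[
\sup f\leq C(B)\Big(1+\int_Wf\rho\Big).
\]
Let $(\cE,H_0)$ be a Hermitian holomorphic bundle with $|\hat F_{H_0}|\leq C\rho$. Assume $\deg\cF/\rk\cF<\deg\cE/\rk\cE$ for all saturated subsheaves with $0<\rk\cF<\rk\cE$, the degrees being computed with $H_0$.

Then there is a metric $H$, uniformly equivalent to $H_0$, such that $\det H=\det H_0$, the trace-free part of $\hat F_H$ vanishes, and $\bar\partial(H_0^{-1}H)\in L^2$.
\end{theorem}

\begin{lemma}\label{lem assumption}
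An asymptotically cylindrical $W$ satisfies these hypotheses, with $\rho=e^{-\delta s}$ on the end and $\delta$ small.
\end{lemma}
\begin{proof}
The first hypothesis follows from \emph{Lemma \ref{lem Liouville}}. Choose a compactly supported smooth function $\rho_0\geq0$ with $\int\rho_0=\int\rho$. By \cite[Proposition 2.7]{HHN}, there is a bounded $u$ with $\Delta u=\rho-\rho_0$. Then $f_1=f-Bu$ is bounded, and subharmonic off the support of $\rho_0$.

Let $U$ be a fixed compact neighbourhood of that support. The function $\max(f_1-\sup_Uf_1,0)$ is subharmonic on $W$ and vanishes on $U$, so it is zero by \emph{Lemma \ref{lem Liouville}}. Hence $\sup_Wf\leq\sup_Uf+CB$. The local mean value inequality bounds $\sup_Uf$ as required.
\end{proof}

\subsection{Linear systems on $K3$ surfaces}

\begin{theorem}[{\cite{SD}, see \cite[Chapter 2, \S3]{Huy}}]\label{thm SD}
Let $Q$ be a nontrivial primitive nef line bundle on a complex projective $K3$ surface. Then $H^1(Q)=H^2(Q)=0$ and $h^0(Q)=Q^2/2+2$. Moreover, $Q$ is globally generated unless $Q^2>0$ and there is an elliptic curve on which $Q$ has degree one.
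\end{theorem}

\subsection{Two facts about Lie groups}

\begin{theorem}[{see \cite[Theorem 1.4]{Kat}}]\label{thm Katz}
A semisimple subalgebra of $\mathfrak{sl}_n(\C)$ which acts irreducibly on $\C^n$ and contains a nilpotent element of rank one is either $\mathfrak{sl}_n(\C)$ or conjugate to $\mathfrak{sp}_n(\C)$.
\end{theorem}

\begin{lemma}\label{lem LS}
For $n\geq2$, a smooth function on $PU(n)$ has at least $n+2$ critical points.
\end{lemma}
\begin{proof}
By the Lusternik-Schnirelmann theorem, it suffices to find a nonzero cup product of $n+1$ classes of positive degree. For $PU(2)=\R\pp^3$, take the cube of the generator modulo $2$. For $n\geq3$, there is a prime $p$ whose highest power $q$ dividing $n$ is at least $3$. By \cite{BB}, $H^*(PU(n),\mathbb F_p)$ is the tensor product of $\mathbb F_p[y]/(y^q)$ with an exterior algebra on $n-1$ generators. This contains a nonzero product of $(q-1)+(n-1)\geq n+1$ classes.
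\end{proof}

\end{document}
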